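\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\def\e{\varepsilon}
\def\b{\beta}
\def\k{\kappa}
\def\L{\Lambda}
\def\D{\mathcal D}
\def\T{\mathcal T}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Smooth solutions of the cohomological equation]{Smooth solutions of the cohomological equation for partially hyperbolic maps with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $C^\infty$ accessible partially hyperbolic diffeomorphism with one-dimensional center. We prove that if $\Phi$ is continuous and $\Phi\circ f-\Phi$ is $C^\infty$, then $\Phi$ is $C^\infty$. No bunching condition is assumed. The same proof shows that, in dimension three, every $C^1$ conjugacy from $f$ to a $C^\infty$ diffeomorphism is $C^\infty$.
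\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is {\it partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero subbundles and a Riemannian metric such that
$$|Df\,v^s|<\min(1,|Df\,v^c|),\qquad |Df\,v^u|>\max(1,|Df\,v^c|)$$
for all $x\in M$ and all unit vectors $v^*\in E^*_x$. The bundles $E^s$ and $E^u$ are tangent to foliations $W^s$ and $W^u$. A {\it chain} is a finite sequence of points in which any two consecutive points lie on a common leaf of one of these foliations. The {\it accessibility class} of $x$ is the set of endpoints of chains starting at $x$, and $f$ is {\it accessible} if this set is all of $M$. Given a function $\varphi$ on $M$, the {\it cohomological equation} for an unknown function $\Phi$ is
\begin{equation}\label{coh}
\Phi\circ f-\Phi=\varphi .
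\end{equation}
Throughout the paper, {\it smooth} means $C^\infty$.

If $f$ is smooth and accessible and $\varphi$ is smooth, a continuous solution of \eqref{coh} is known to have a certain number of derivatives. This number depends on the rates of $f$ along $E^c$ and is in general finite (see below). We remove this limitation when $E^c$ is a line bundle, and thus in particular on all three-manifolds.

\begin{Thm}\label{main}
Let $f$ be a smooth accessible partially hyperbolic diffeomorphism with $\dim E^c=1$, and let $\varphi$ be a smooth function. Then every continuous solution of \eqref{coh} is smooth.
\end{Thm}

We assume neither that $f$ preserves a volume nor that $E^c$ is tangent to a foliation. Accessibility holds on a $C^1$ open and $C^\infty$ dense set of partially hyperbolic diffeomorphisms with one-dimensional center \cite{Di}, \cite{BHHTU}.

Following Katok and Kononenko \cite{KK}, put
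\begin{equation}\label{pcf}
\ell_\varphi(x,y):=\begin{cases}
\sum_{n\ge0}\big(\varphi(f^nx)-\varphi(f^ny)\big),& y\in W^s(x),\\
\sum_{n\ge1}\big(\varphi(f^{-n}y)-\varphi(f^{-n}x)\big),& y\in W^u(x).
\end{cases}
\end{equation}
Theorem~\ref{main} shows that these sums give all the obstructions to smooth solvability.

\begin{Cor}\label{cor}
For $f$ and $\varphi$ as in Theorem~{\rm\ref{main}}, the following are equivalent:
\begin{enumerate}
\item[(i)] $\sum_i\ell_\varphi(x_i,x_{i+1})=0$ for every closed chain $(x_i)$;
\item[(ii)] after a constant is added to $\varphi$, \eqref{coh} has a continuous solution;
\item[(iii)] after a constant is added to $\varphi$, \eqref{coh} has a smooth solution.
\end{enumerate}
If $f$ preserves a smooth volume, then every measurable solution of \eqref{coh} agrees almost everywhere with a smooth one.
\end{Cor}

Indeed, Wilkinson \cite[Theorem A, I and III]{Wi} proved that (i) and (ii) are equivalent, and that measurable solutions have continuous versions if $f$ is volume preserving and center bunched. Center bunching is automatic when $\dim E^c=1$.

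Accessibility cannot be omitted. If $f$ is the product of an Anosov diffeomorphism with the identity of the circle, then any continuous function of the circle variable solves \eqref{coh} with $\varphi=0$. Dolgopyat \cite{Do} has given an ergodic, nonaccessible example in which $\varphi$ is smooth and the solution is continuous but not $C^1$.

The study of \eqref{coh} for Anosov diffeomorphisms goes back to Liv\v sic \cite{Li}. In that case smoothness of solutions was proved by de la Llave, Marco and Moriy\'on \cite{LMM}; see also Journ\'e \cite{Jo}. Their arguments use the fact that the stable and unstable directions span the tangent space. For partially hyperbolic maps, Veech \cite{Ve} treated toral automorphisms and Dolgopyat \cite{Do} treated compact group extensions. Katok and Kononenko \cite{KK} obtained smoothness under hypotheses which include the smoothness of $E^s$ and $E^u$.

The closest earlier result is that of Wilkinson \cite[Theorem A, IV]{Wi}: for smooth data and accessible $f$, continuous solutions are $C^r$ provided that $f$ is {\it strongly $r$-bunched}. At a periodic point with a stable multiplier $\lambda_s$ and a center multiplier $\lambda_c$, this condition forces $|\lambda_s|<\min(|\lambda_c|,|\lambda_c|^{-1})^r$. A single hyperbolic periodic point therefore limits the conclusion to finitely many derivatives. This already happens for arbitrarily small perturbations of the time-one map of a geodesic flow in negative curvature. As far as we know, it has remained open whether bunching is needed, even in dimension three. Theorem~\ref{main} answers this question for $\dim E^c=1$. We do not settle the case $\dim E^c\ge2$.

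Our approach has a loose parallel in the work of Baouendi, Rothschild and Zaitsev \cite{BRZ} on formal equivalences of real submanifolds of complex space. They prove a {\it basic identity}, which determines a map along a Segre variety from a finite jet at one point, and iterate it along chains of such varieties. It follows that divergence can only occur transversally to the CR orbits \cite[Theorems 8.1 and 9.1, Corollary 10.3]{BRZ}. Here stable and unstable leaves correspond to Segre varieties, and accessibility classes to CR orbits. Since a continuous solution has no jets, we prove a basic identity for its {\it amplitudes}, which are normalized finite differences in the center direction. Since our foliations are only H\"older continuous, a further argument is needed at the zeros of an amplitude. As in \cite{BRZ}, it works with approximations of finite order and tolerates the loss of a fixed proportion of that order. We do not use the approximation theorems of Artin and Wavrik which complete the proof in \cite{BRZ}.

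Several ideas are borrowed. Polynomial interpolation between leaves comes from \cite{Jo}. The thin sets on which we interpolate are variants of the juliennes of Pugh and Shub, as used in \cite{BW}. That accessibility spreads a failure of regularity over the manifold is the guiding principle of \cite{Wi}, and the use of quadrilaterals goes back to Brin \cite{Br}. Finite-dimensionality of smooth invariant families of functions along contracted leaves is familiar from nonstationary normal forms and from the templates of Tsujii and Zhang \cite{TZ}.

Section~\ref{local} collects local facts, and in \S\ref{red} we reduce Theorem~\ref{main} to a more general statement. Amplitudes are introduced in \S\ref{amp}, and the basic identity is proved in \S\ref{interp} and \S\ref{basicsec}. In \S\ref{chains} we iterate along chains and find a hypersurface tangent to $E^s\oplus E^u$ wherever an amplitude is nonzero. These hypersurfaces are continued across the zeros in \S\ref{cont}, and the proof ends in \S\ref{final}. Conjugacies are treated in \S\ref{conj}.

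\section{Local structure of the invariant foliations}\label{local}

From now on $f$ is smooth and partially hyperbolic with $\dim E^c=1$. We may take the metric to be smooth. Every statement about $W^s$ has a counterpart for $W^u$, obtained by replacing $f$ with $f^{-1}$. The letters $C$ and $c$ denote a large constant and a small positive exponent. They may change from line to line, but do not depend on the points or on the small parameters.

\subsection{Leaves and holonomies}
By the {\it chart at $x$} we mean $\exp_x^{-1}$, with coordinates $(s,t,u)\in E^s_x\oplus E^c_x\oplus E^u_x$. We fix a small $r>0$ and let $W^s_r(x)$ be the open ball of radius $r$ about $x$ in its leaf. We write $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$.

The following facts are standard (see \cite{HPS}, \cite{PSW}). The three bundles, and the local holonomy maps of $W^s$, are H\"older continuous. The leaves are smooth and simply connected, and the local leaves vary continuously in the $C^\infty$ topology. In the chart at $x$, the local leaves near $x$ are graphs of small slope over the $s$ variable. A $C^1$ curve tangent to $E^s$ lies in a stable leaf.

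Put
$$\nu_n(x):=\prod_{0\le i<n}\|Df|_{E^s_{f^ix}}\|,\qquad \lambda_n(x):=\|Df^n|_{E^c_x}\|.$$
Choose $\k<1<\L$ such that, for $f$ and for $f^{-1}$, we have $\|Df\|\le\L$ and
\begin{equation}\label{rates}
\nu_n\le\k^n,\qquad \L^{-n}\le\nu_n/\lambda_n\le\k^n,\qquad |D^kf^n|\le C_k\L^{nk}.
\end{equation}
The chain rule and induction on $k$ give
\begin{equation}\label{leaf}
\big|D^k(f^n|_{W^s_{2r}(x)})\big|\le C_k\,\nu_n(x),\qquad k\ge1.
\end{equation}

For $y\in W^s_r(x)$, the ratio $\lambda_n(x)/\lambda_n(y)$ converges exponentially fast to a positive limit. Let $H_{xy}\colon E^c_x\to E^c_y$ be the linear map which multiplies lengths by this limit and preserves an orientation of $E^c$ over $W^s_r(x)$. Then, in a chart,
\begin{equation}\label{hol}
Df\circ H_{xy}=H_{fx,fy}\circ Df,\qquad |H_{xy}v-v|\le C\dist(x,y)^c|v|.
\end{equation}

\subsection{Dynamical coordinates on transversals}
In the next lemma, $E'\oplus E''$ is either $E^s\oplus E^{cu}$ or $E^{cs}\oplus E^u$, and $\pi''$ is the projection onto $E''$.

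\begin{Lem}\label{branch}
Let $h>0$ be small, $1\le n\le C|\log h|$, and $y_j=f^jy$. Let $\rho_0,\dots,\rho_n\in(0,Ch]$ satisfy, for $i\le j$,
\begin{equation}\label{weights}
\|Df^{j-i}|_{E'_{y_i}}\|\le C\rho_j/\rho_i,\qquad \|Df^{i-j}|_{E''_{y_j}}\|\le C\rho_i/\rho_j .
\end{equation}
Let $\Gamma$ be the graph, in the chart at $y$, of a map $g$ from the ball of radius $\rho_0/h$ in $E''_y$ to $E'_y$, with $g(0)=0$ and $|D^kg|\le C_k(h/\rho_0)^{k-1}$ for $k\ge1$. Let $\dist(q,y_n)\le Ch\rho_n$, and put
$$\zeta:=\rho_n^{-1}\,\pi''\circ\exp_q^{-1}\circ f^n .$$
Then, on any ball of fixed radius about $0$ in $E''_q$, the map $\zeta|_\Gamma$ has a smooth right inverse $\Theta=\exp_y(\rho_0Z)$, depending continuously on $y$ and $g$, with
\begin{gather}
|D^kZ|\le C_kh^{(k-1)/2},\qquad k\ge1,\label{tame}\\
Z(\xi)=\big(I+Dg(0)\big)\frac{\rho_n}{\rho_0}Df^{-n}\iota\xi+O(h^c).\label{linear}
\end{gather}
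Here $\iota\colon E''_q\to E''_{y_n}$ is the inverse of $\pi''\circ D\exp_q^{-1}$.
\end{Lem}

\begin{proof}
We look for the orbit of $\Theta(\xi)$ in the form $\exp_{y_j}(\rho_jZ_j)$, where $Z_j=Z_j'+Z_j''$. The equations to be solved are
\begin{gather*}
Z_{j+1}=\frac{\rho_j}{\rho_{j+1}}Df\,Z_j+Q_j(Z_j),\qquad 0\le j<n,\\
Z_0'=Dg(0)Z_0''+Q_{-1}(Z_0''),\qquad Z_n''=\iota\xi+Q_n(Z_n).
\end{gather*}
On bounded sets, the $Q_j$ and their first derivatives are $O(h^c)$, and their derivatives of order $k\ge2$ are $O(h^{k-1})$.

Without the $Q_j$, the system is solved by going backward in $E''$ and then forward in $E'$. By \eqref{weights} this solution is $O(|\xi|)$. For arbitrary inhomogeneous terms, the same procedure gives a solution operator of norm at most $Cn$ in the maximum norm. Since $nh^c\to0$, the contraction principle gives a unique solution of the full system near the linear one, at distance $O(nh^c)$ from it. With $Z=Z_0$ and a smaller $c$, this is \eqref{linear}. Differentiating the system in $\xi$, we find $|DZ_j|\le C$ and, by induction, $|D^kZ_j|\le C_k(nh)^{k-1}$. This proves \eqref{tame}.
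\end{proof}

Since $\dim\Gamma=\dim E''$, the map $\zeta|_\Gamma$ is a local diffeomorphism at each point of the image of $\Theta$. Note also that the $k$th derivatives of $\rho_0Z$ are $O(h^{k/2})$.

\subsection{Criteria for smoothness}
We shall use two known results.

{\it Journ\'e's theorem} \cite{Jo}. A function which is uniformly smooth along the leaves of two transverse continuous foliations with uniformly smooth leaves is smooth.

{\it Campanato's criterion} \cite{Ca}. Suppose that on every ball of radius $t$ a continuous function is within $Ct^b$ of a polynomial of degree at most $d$, where $C,b,d$ do not depend on the ball. Then the function is $C^j$ for every integer $j<b$. On a manifold, one may use on each ball the chart at its center. Indeed, comparing the polynomials for the radii $t$ and $2t$ gives uniform Taylor expansions of order $j$ at all points, and this property does not depend on the chart.

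We shall also use the interpolation inequalities on a ball,
\begin{equation}\label{kolm}
\|A\|_{C^j}\le C_m\|A\|_{C^0}^{1-j/m}\|A\|_{C^m}^{j/m},\qquad 0\le j\le m.
\end{equation}

\section{Reduction of Theorem~\ref{main} to a statement on admissible maps}\label{red}

\begin{Def}
{\rm A map $\Phi$ from $M$ to a Euclidean space $V$ is {\it admissible} if
\begin{enumerate}
\item[(i)] $\Phi$ is H\"older continuous;
\item[(ii)] $\Phi$ is smooth along the leaves of $W^s$ and $W^u$, and its leafwise derivatives of each order are bounded on $M$;
\item[(iii)] there are smooth maps $F^\pm\colon M\times V\to V$ with $\Phi(f^{\pm1}x)=F^\pm(x,\Phi(x))$.
\end{enumerate}}
\end{Def}

Since $\Phi$ is bounded, we may take $F^\pm$ with compact support. Accessibility is not assumed in the following statement.

\begin{Thm}[Main Technical Theorem]\label{tech}
If there is an admissible map which is not smooth, then some accessibility class of $f$ is contained in a countable union of smooth hypersurfaces tangent to $E^s\oplus E^u$. In particular, $f$ is not accessible.
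\end{Thm}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}, assuming Theorem~{\rm\ref{tech}}]
By \cite[Theorem A, II]{Wi}, if $f$ is accessible and $\varphi$ is H\"older continuous, then every continuous solution $\Phi$ of \eqref{coh} is H\"older continuous. This result requires no bunching. Iterating \eqref{coh} gives $\Phi(y)-\Phi(x)=\ell_\varphi(x,y)$ along each leaf. By \eqref{leaf}, the series \eqref{pcf} and all their leafwise derivatives converge uniformly on local leaves. Finally, (iii) holds with $F^+(x,w)=w+\varphi(x)$ and $F^-(x,w)=w-\varphi(f^{-1}x)$. Hence $\Phi$ is admissible, and therefore smooth.
\end{proof}

In \S\ref{amp}--\S\ref{final} we fix an admissible map $\Phi$ which is not smooth, and a H\"older exponent $\alpha\in(0,1)$ for it.

\section{Amplitudes of an admissible map}\label{amp}

For an integer $d\ge1$ and $0<t\le r$, put
$$N(t):=\sup_{x\in M}\ \inf_{\deg P\le d}\ \sup_{|z|\le t}|\Phi(\exp_xz)-P(z)|.$$
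Then $N(t)\le Ct^\alpha$. By Campanato's criterion, we can fix $d$ so that $N(t)/t^d$ is unbounded. The next lemma is a version of the selection of P\'olya peaks in function theory.

\begin{Lem}\label{peaks}
Let $\omega(t)=\max(t^\alpha,t^d)$. There is a sequence of numbers $\e\to0$ such that $N(\e)\ge\e^d$ and $N(t)\le2N(\e)\,\omega(t/\e)$ for $0<t\le r$.
\end{Lem}

\begin{proof}
For fixed $t_0$, the function $N(t)/\omega(t/t_0)$ is bounded. Choose $\e$ at which it is at least half of its supremum. Since $\omega$ is submultiplicative, the second inequality holds. Comparison with $t=t_0$ gives $N(\e)/\e^d\ge N(t_0)/(2t_0^d)$. Now choose a sequence of $t_0$ for which the right-hand side tends to infinity. Since $N$ is bounded, $\e\to0$.
\end{proof}

From now on $\e$ belongs to this sequence, $N:=N(\e)$, and the dependence on $\e$ is suppressed. Let $P_x$ be a best approximating polynomial at $x$ for the radius $\e$. Define $R_x$ by
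$$\Phi(\exp_xz)=P_x(z)+N\,R_x(z/\e),\qquad |z|\le r.$$

\begin{Lem}\label{profile}
The following hold uniformly in $x$ and $\e$.
\begin{enumerate}
\item[(i)] $|R_x(z)|\le C(1+|z|)^{d+1/2}$.
\item[(ii)] On the ball of radius $r$, $P_x$ and its derivatives are $O(N\e^{-d-1/2})$.
\item[(iii)] $|R_x(z)-R_x(z')|\le C|z-z'|^\alpha(1+|z|+|z'|)^{d+1}$ for $z,z'=O(\e^{-1/2})$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $P^j$ be a best approximation at $x$ for the radius $\min(2^j\e,r)$, with $P^0=P_x$. By Lemma~\ref{peaks}, the coefficients of degree $i$ of $N^{-1}(P^{j+1}-P^j)(\e z)$ are $O(\omega(2^j)2^{-ij})$. Summing over $1\le2^j\le2|z|$ gives $|R_x(z)|\le C(1+|z|)^d\log(2+|z|)$, which proves (i). Since $\Phi$ is bounded and $N\ge\e^d$, (ii) follows from (i).

Summing the nonconstant terms over $|z|\le2^j\le1$ gives (iii) for $z'=0$. In general, by (i), we may assume $|z-z'|\le1$. Put $y=\exp_x(\e z')$ and $\psi=\exp_y^{-1}\circ\exp_x$. Then
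$$R_x(z)=R_y\big(\psi(\e z)/\e\big)+N^{-1}(P_y\circ\psi-P_x)(\e z).$$
The case already proved applies to the first term. On $|z-z'|\le1$, the second term is $O((1+|z'|)^{d+1})$ by (i), and its derivatives of order $d+1$ are $O(\e^{1/2})$ by (ii). Its gradient is therefore $O((1+|z'|)^{d+1})$.
\end{proof}

For quantities depending on tangent vectors $z,v,\dots$, we write
$$X\approx X'\quad\text{if}\quad |X-X'|\le C\e^c(1+|z|+|v|+\cdots)^C .$$
Let $\Delta_vR(z):=R(z+v)-R(z)$. For $k>d$ and $v\in T_xM$, the {\it amplitude of order $k$} is
$$a^k(x,v):=N^{-1}\sum_{i=0}^k(-1)^{k-i}\binom ki\Phi\big(\exp_x(i\e v)\big)=\Delta_v^kR_x(0).$$
Relations involving $R_x$ will be asserted only for vectors of length $O(\e^{-1/2})$. For longer vectors we have $a^k(x,v)\approx0$, since $|a^k|\le C\e^{-d}$. In all cases $|a^k(x,v)|\le C(1+|v|)^C$.

\begin{Lem}\label{curve}
Let $k>d$. Let $\gamma\colon[0,k]\to M$ be a curve such that $\e^{-1}\exp_x^{-1}\gamma(t)\approx z+tv$ and $|\gamma^{(i)}|\le C\e^i(1+|v|)^i$ for $1\le i\le k$. Then
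$$N^{-1}\Delta_1^k(\Phi\circ\gamma)(0)\approx\Delta_v^kR_x(z).$$
In particular,
\begin{align}
a^k(\exp_x(\e z),v')&\approx\Delta_v^kR_x(z)&&\text{if $v'\approx v$ in the chart at $x$,}\label{move}\\
\Delta_u^kR_x(z)&\approx0&&\text{if }u\in E^s_x\cup E^u_x.\label{along}
\end{align}
\end{Lem}

\begin{proof}
By Lemma~\ref{profile} (ii), the $k$th derivative of $N^{-1}P_x\circ\exp_x^{-1}\circ\gamma$ is $O(\e^{1/2}(1+|v|)^k)$. Lemma~\ref{profile} (iii) now gives the first statement. For \eqref{move}, take $\gamma$ to be a geodesic of $M$. For \eqref{along}, take a geodesic of the leaf through $\exp_x(\e z)$, with initial velocity $\e u'$ where $u'\approx u$. Then the $k$th derivative of $\Phi\circ\gamma$ is $O(\e^k|u|^k)$, and $N\ge\e^d$.
\end{proof}

Let $B^\pm(x)$ be the derivative of $F^\pm$ in its second variable at $(x,\Phi(x))$. These matrices are uniformly smooth along the leaves.

\begin{Lem}\label{equiv}
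If $k\ge d(d+1)/\alpha$, then $a^k(f^{\pm1}x,Df^{\pm1}v)\approx B^\pm(x)\,a^k(x,v)$.
\end{Lem}

\begin{proof}
Put $\gamma(t)=\exp_x(t\e v)$ and $p(t)=P_x(t\e v)$. The polynomial $P_x(\e z)-\Phi(x)$ has degree at most $d$ and coefficients $O(\e^\alpha)$. Since $\Phi\circ\gamma=p+NR_x(tv)$, Taylor's formula gives
$$N^{-1}\big(\Phi(f^{\pm1}\gamma(t))-F^\pm(\gamma(t),p(t))\big)\approx B^\pm(x)R_x(tv).$$
Up to a power of $1+|v|$, the derivatives of order $i\ge1$ of $\gamma$ and $p$ are $O(\e^{i\alpha/d})$. Hence the $k$th derivative of $N^{-1}F^\pm(\gamma,p)$ is $\approx0$. Apply $\Delta_1^k$, and use Lemma~\ref{curve} for the curve $f^{\pm1}\circ\gamma$.
\end{proof}

\section{Interpolation between nearby leaves}\label{interp}

In this section we show that, along a leaf, an amplitude is close to a smooth function. The bounds on the derivatives of this function are crude, and will be improved in \S\ref{basicsec}.

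For $y\in W^s_r(x)$, let $\T_y$ be the transversal $\{s=s(y)\}$ in the chart at $x$. For $v\in E^c_x$, let $w(y)$ be the vector tangent to $\T_y$ at $y$ which is congruent to $H_{xy}v$ modulo $E^s_y$.

\begin{Pro}\label{smoothing}
There is an integer $k_0\ge d(d+1)/\alpha$ with the following property. For each fixed $k\ge k_0$, and all $x\in M$ and $v\in E^c_x$, there is a smooth map $A\colon W^s_r(x)\to V$ such that
$$A(y)\approx a^k(y,w(y)),\qquad \|A\|_{C^j}\le C_j\e^{-d}\quad\text{for all }j.$$
\end{Pro}

\begin{proof}
If $v=0$ or $|v|>\e^{-1/2}$, take $A=0$. Otherwise, fix $\eta\in(0,1/4]$ with $\k\le\L^{-4\eta}$, and put
$$\rho_j:=\e|v|\lambda_j(x),\qquad h:=\rho_0^\eta\le\e^{\eta/2}.$$
Let $n$ be the first integer such that $\nu_n(x)\le h\rho_n$. By \eqref{rates}, $n$ is comparable to $|\log h|$. For $j<n$ we have $\rho_j\le\min(\rho_0\L^j,\k^j/h)$. The first entry is at most $h$ if $\L^j\le\rho_0^{-1/2}$, and the second is at most $h$ otherwise. Thus $\rho_j\le\L h$ for all $j\le n$.

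The ratios $\lambda_j(x)/\lambda_j(y)$ are bounded above and below. Hence Lemma~\ref{branch} applies at every $y\in W^s_r(x)$, with $E''=E^{cu}$, $\Gamma=\T_y$ and $q=f^nx$. The map $\zeta$ is the same for all $y$. Denote its inverse on $\T_y$ by $\Theta_y=\exp_y(\rho_0Z_y)$. If $e=Df^nv/|Df^nv|$, then \eqref{linear} and the definition of $H_{xy}$ give
\begin{equation}\label{nodes}
\e^{-1}\rho_0Z_y(ie)\approx i\,w(y),\qquad 0\le i\le k.
\end{equation}

Complete $e$ to an orthonormal basis of $E^{cu}_q$, and let $G$ be the set of points with coordinates in $\{0,\dots,k\}$. For $\b\in G$, let $p_\b(y)$ be the intersection of $\T_y$ with the local stable leaf of $\Theta_x(\b)$, and put $\zeta_\b(y):=\zeta(p_\b(y))$. Up to time $n$, the orbit of $\Theta_x(\b)$ stays within $Ch$ of that of $x$. Since $nh^c$ is small, it follows that $\nu_n(\Theta_x(\b))\le C\nu_n(x)$. By \eqref{leaf} and the choice of $n$,
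$$\|\zeta_\b-\b\|_{C^j}\le C_jh .$$
Moreover, $p_\b(y)=\Theta_y(\zeta_\b(y))$. Indeed, the set of $y$ where this holds is closed and contains $x$. It is also open, because $(s,\zeta)$ is a local coordinate system at such a point.

Let $(b_\b)_{\b\in G}$ be the coefficients of the finite difference $\Delta_e^k$ at the origin. The functional they define annihilates the polynomials of degree less than $k$. Evaluation on $G$ is injective on these polynomials. Therefore, by orthogonal projection, we obtain coefficients $b_\b(y)$ such that $\|b_\b(\cdot)-b_\b\|_{C^j}\le C_jh$ and
\begin{equation}\label{kill}
\sum_\b b_\b(y)\,Q(\zeta_\b(y))=0\quad\text{whenever }\deg Q<k.
\end{equation}
Define
$$A(y):=N^{-1}\sum_\b b_\b(y)\,\Phi(p_\b(y)).$$
Each $p_\b$ is a uniformly smooth parametrization of a local stable leaf, so $\|A\|_{C^j}\le C_j\e^{-d}$.

Now write
$$\Phi\circ\Theta_y=P_y(\rho_0Z_y)+NR_y(\e^{-1}\rho_0Z_y).$$
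By \eqref{tame} and Lemma~\ref{profile} (ii), the $k$th derivatives of the first term are $O(N\e^{-d-1/2}h^{k/2})$. By \eqref{kill}, this term contributes $O(\e^{1/2})$ to $A(y)$, provided that $k_0\ge4(d+1)/\eta$. By \eqref{nodes} and Lemma~\ref{profile}, the contribution of the second term is $\approx\Delta^k_{w(y)}R_y(0)=a^k(y,w(y))$.
\end{proof}

We now fix $K:=2k_0$ and write $a:=a^K$.

\begin{Lem}\label{slide}
If $v\in E^c_x$ and $u\in E^s_x$, then $a(x,v+u)\approx a(x,v)$.
\end{Lem}

\begin{proof}
We first show that
\begin{equation}\label{mixed}
\Delta_u\Delta_v^{k_0}R_x(z)\approx0 .
\end{equation}
Put $x'=\exp_x(\e z)$. Choose $v'\in E^c_{x'}$ with $v'\approx v$, and $y\in W^s_r(x')$ with $\e^{-1}\exp_x^{-1}y\approx z+u$. Let $A$ be given by Proposition~\ref{smoothing} for $x'$, $v'$ and $k=k_0$. Since $|A|\le C(1+|v|)^C$, inequality \eqref{kolm} with $m=2d$ gives $\|A\|_{C^1}\le C\e^{-1/2}(1+|v|)^C$. Hence $A(y)\approx A(x')$. Since $w(y)\approx v$ by \eqref{hol}, relation \eqref{mixed} follows from \eqref{move}.

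Next, $\Delta_{v+u}=\Delta_v+T_v\Delta_u$, where $T_v$ is translation by $v$. In the binomial expansion of $\Delta_{v+u}^K$, every term other than $\Delta_v^K$ contains a factor $\Delta_u\Delta_v^{k_0}$ or a factor $\Delta_u^{k_0}$. The lemma follows from \eqref{mixed} and \eqref{along}.
\end{proof}

Let $A_{x,v}$ be the map given by Proposition~\ref{smoothing} for $k=K$. By Lemma~\ref{slide},
\begin{equation}\label{Aa}
A_{x,v}(y)\approx a(y,H_{xy}v),\qquad y\in W^s_r(x).
\end{equation}

\section{The basic identity}\label{basicsec}

We first use the contraction of the leaves to remove the factor $\e^{-d}$.

\begin{Pro}\label{bernstein}
There is $\theta>0$ such that $\|A_{x,v}\|_{C^j}\le C_j(1+|v|)^\theta$ for all $j$, uniformly in $x$, $v$ and $\e$.
\end{Pro}

\begin{proof}
By \eqref{Aa}, \eqref{hol} and Lemma~\ref{equiv}, on $W^s_r(x)$ we have
\begin{equation}\label{rel}
A_{x,v}=(B^-A_{fx,Dfv})\circ f+\mathcal E^-,\qquad A_{fx,Dfv}\circ f=B^+A_{x,v}+\mathcal E^+,
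\end{equation}
where $\mathcal E^\pm\approx0$. Fix $\theta$ so that $|A_{x,v}|\le C(1+|v|)^\theta$ and $|\mathcal E^\pm|\le C\e^c(1+|v|)^\theta$. We also know that $\|\mathcal E^\pm\|_{C^m}\le C_m\e^{-d}$ for every $m$. Taking $m$ large in \eqref{kolm}, we obtain
\begin{equation}\label{err}
\|\mathcal E^\pm\|_{C^j}\le C_j\e^{c/2}(1+|v|)^\theta\quad\text{for all }j.
\end{equation}

Let $\nabla$ be the covariant derivative of the leaves, and put
$$M_j:=\sup_{x,v,y}\,(1+|v|)^{-\theta}|\nabla^jA_{x,v}(y)|.$$
For each $\e$ these numbers are finite, and $M_0\le C$. Let $B_0$ be a bound for $\|B^\pm\|$. Differentiating the first relation in \eqref{rel}, we get
$$M_j\le B_0\L^\theta\k^jM_j+C_j(1+M_0+\dots+M_{j-1}).$$
For all large $j$ we have $B_0\L^\theta\k^j\le1/4$. By \eqref{kolm}, the last term is at most $M_j/4+C_j'$. Hence $M_j\le2C_j'$. The remaining values of $j$ follow from \eqref{kolm}.
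\end{proof}

Combining this with \eqref{Aa}, we obtain, for $y\in W^s_r(x)$ and bounded $v\in E^c_x$,
\begin{equation}\label{lip}
|a(y,H_{xy}v)-a(x,v)|\le C\big(\dist(x,y)+\e^c\big).
\end{equation}

Suppose that $(x_\e,v_\e)\to(x,v)$ in $E^c$ along a subsequence. By Proposition~\ref{bernstein}, we may pass to a further subsequence such that, for every $n\ge0$, the maps $A_{f^nx_\e,Df^nv_\e}$ converge locally in $C^\infty$ to a map $A_n$ on $W^s_r(f^nx)$. By \eqref{rel} and \eqref{err},
\begin{equation}\label{limit}
A_n\circ f^n=B_n^+A_0,\qquad A_0=B_n^-\,(A_n\circ f^n),\qquad \|A_n\|_{C^j}\le C_j\L^{\theta n}.
\end{equation}
Here $B_n^\pm$ are products of $n$ matrices $B^\pm$ along the orbit. They are smooth on $W^s_r(x)$ and have norm at most $B_0^n$. Fix an integer $l$ with $B_0\L^\theta\k^{l+1}<1$. Denote by $j^l_p$ the Taylor polynomial of order $l$ at $p$, in normal coordinates of the leaf.

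\begin{Thm}[Basic Identity]\label{basic}
For all $y_0,y\in W^s_r(x)$,
$$A_0(y)=\lim_{n\to\infty}B_n^-(y)\,\Big(j^l_{f^ny_0}\big[(B_n^+A_0)\circ f^{-n}\big]\Big)(f^ny).$$
The right-hand side depends only on the $l$-jet of $A_0$ at $y_0$, and is linear in it. In particular, either $A_0\equiv0$, or the $l$-jet of $A_0$ vanishes nowhere.
\end{Thm}

\begin{proof}
By \eqref{limit}, the expression in square brackets equals $A_n$ near $f^ny_0$. Since $\dist(f^ny,f^ny_0)\le C\k^n$, Taylor's formula shows that the $n$th term differs from $B_n^-(y)A_n(f^ny)=A_0(y)$ by $O\big((B_0\L^\theta\k^{l+1})^n\big)$.
\end{proof}

Let $Y$ be the set of points $x\in M$ for which, along some subsequence, there are $(x_\e,v_\e)\to(x,v)$ in $E^c$ such that $a(x_\e,v_\e)$ has a nonzero limit.

\begin{Cor}\label{Y}
The set $Y$ is not empty. If $x\in Y$, there is a smooth map $A$ on $W^s_r(x)$, with nowhere vanishing $l$-jet, such that $x\in\{A\ne0\}\subset Y$. In particular, $Y\cap W^s_r(x)$ is dense in $W^s_r(x)$.
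\end{Cor}

\begin{proof}
Choose $x_\e$ such that, on the unit ball, the distance from $R_{x_\e}$ to the polynomials of degree at most $d$ is at least $1/2$. By Lemma~\ref{profile}, along a subsequence $x_\e\to x$, and $R_{x_\e}$ converges locally uniformly, in a local orthonormal frame, to a map $R$ on $T_xM$. By \eqref{along}, $\Delta_u^KR=0$ for $u\in E^s_x\cup E^u_x$. If $x\notin Y$, then \eqref{move} gives $\Delta_v^KR=0$ for $v\in E^c_x$ as well. In that case $R$ is a polynomial of degree less than $K$ in each variable of a linear coordinate system, and hence is a polynomial. Its degree is at most $d$ by Lemma~\ref{profile} (i), contrary to the choice of $x_\e$. Thus $x\in Y$.

For the second statement, take $A=A_0$ in Theorem~\ref{basic} and use \eqref{Aa}.
\end{proof}

\section{Iteration along chains}\label{chains}

An {\it integral disc} is a smooth embedded open disc $\D\subset M$ of codimension one which is everywhere tangent to $E^s\oplus E^u$. By Peano's theorem, short segments in the $s$ variable lift to curves in $\D$ tangent to $E^s$. Hence $\D$ contains stable plaques of locally uniform size through all its points, and likewise unstable plaques. Near $x\in\D$, it therefore coincides with the union of the small unstable plaques through a small stable plaque of $x$. In particular, the germ at $x$ of an integral disc is unique if it exists. We denote it by $\D_x$.

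\begin{Pro}\label{disc}
Every $x\in Y$ lies on an integral disc $\D$ such that $Y\cap\D$ is dense in $\D$.
\end{Pro}

\begin{proof}
Take $(x_\e,v_\e)\to(x,v)$ as in the definition of $Y$. We may assume that $R_{x_\e}\to R$. Then $a_0:=\Delta_v^KR(0)\ne0$, and in particular $v\ne0$. We work in the chart at $x$ and let $\pi$ be the projection along $v$ onto $E^s_x\oplus E^u_x$. For $p,q$ near $x$, the projections of $W^u_r(p)$ and $W^s_r(q)$ meet transversally in exactly one point. Over this point, let $G(p,q)\,v$ be the vector from the first leaf to the second. The real function $G$ is continuous. We claim that, for small $\delta>0$,
\begin{equation}\label{close}
G(p,q)=0\quad\text{for all }p\in W^s_\delta(x),\ q\in W^u_\delta(x).
\end{equation}

Let $L$ be a large integer, and suppose that $G(p,q)<0$ for such a pair. Fix $\tau\in[0,KL]$ and put $x'_\e=x_\e+\e\tau v$. Choose paths $p_t$ in $W^s_{2\delta}(x_\e)$ and $q_t$ in $W^u_{2\delta}(x'_\e)$, $0\le t\le1$, which start at $x_\e$ and $x'_\e$ and whose endpoints tend to $p$ and $q$ as $\e\to0$. Then $G(p_0,q_0)=\e\tau\ge0$, whereas $G(p_1,q_1)<0$ for small $\e$. Hence $G(p_t,q_t)=0$ for some $t$. This gives a chain from $x_\e$ to $x'_\e$ with four legs, each of length $O(\delta)$.

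Transport $v_\e$ along this chain by the maps $H$. By \eqref{hol}, the resulting vector $v'_\e$ satisfies $|v'_\e-v|\le C\delta^c+o(1)$. Four applications of \eqref{lip} give
$$|a(x'_\e,v'_\e)-a(x_\e,v_\e)|\le C\delta+o(1).$$
Let $\e\to0$, and use \eqref{move} and Lemma~\ref{profile} (iii). If $\delta$ is small enough in terms of $L$, we obtain
\begin{equation}\label{const}
|\Delta_v^KR(\tau v)-a_0|\le|a_0|/2
\end{equation}
for all $\tau\in[0,KL]$. If instead $G(p,q)>0$, the same argument gives \eqref{const} for all $\tau\in[-KL,0]$.

Let $\tau_0$ be the left endpoint of the interval so obtained. Since
$$\Delta_{Lv}=(I+T_v+\dots+T_v^{L-1})\Delta_v,$$
the vector $\Delta_{Lv}^KR(\tau_0v)$ is a sum of $L^K$ terms to which \eqref{const} applies. Its norm is therefore at least $L^K|a_0|/2$. By Lemma~\ref{profile} (i), it is also at most $CL^{d+1/2}$, with $C$ independent of $L$ and $\delta$. Choosing first $L$ and then $\delta$, we reach a contradiction. This proves \eqref{close}.

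Thus $W^u_r(p)$ and $W^s_r(q)$ meet in a point $[p,q]$. Let $\D$ be the set of these points. If $\pi[p,q]=\pi[p',q']$, then this common value is also $\pi[p,q']$. Since $\pi$ is injective on local leaves, $[p,q]=[p,q']=[p',q']$, and so $p=p'$ and $q=q'$. By invariance of domain, $\D$ is the graph of a continuous function over an open set, and the projected leaves form two transverse continuous foliations of this set. The function is uniformly smooth along both, so $\D$ is smooth by Journ\'e's theorem. It contains stable and unstable plaques through each of its points, and is therefore an integral disc. Finally, apply Corollary~\ref{Y} first to $W^s_r(x)$, and then to $W^u_r(p)$ for $p\in Y\cap W^s_\delta(x)$. This shows that $Y\cap\D$ is dense in $\D$.
\end{proof}

\section{Continuation of integral discs}\label{cont}

Let $\D$ be an integral disc through $x$, and let $y\in W^s(x)$. Stable holonomy carries the plaques of $\D$ near $x$ to plaques near $y$. Their union is the germ at $y$ of a topological hypersurface, which we denote by $S_y(\D)$. Although the holonomy is only H\"older continuous, we have the following.

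\begin{Pro}\label{extend}
The germ $S_y(\D)$ is a smooth hypersurface.
\end{Pro}

\begin{proof}
The construction commutes with $f$, so we may assume that $y\in W^s_{r/2}(x)$. Let $S$ be a representative of the germ. All estimates below remain uniform when $(x,y)$ is replaced by a nearby pair in $\D\times S$ lying on one local leaf. We fix a large integer $k$ and let $m\to\infty$. Constants may depend on $k$, except those implied in the notation $\L^{O(m)}$.

{\it Step 1. Coordinates.} Put $x_m=f^mx$ and $\sigma=\L^{-4m}$, and use the chart at $x_m$. The hypersurface $f^m\D$ is tangent to $E^s\oplus E^u$. By \eqref{rates} and the implicit function theorem, it contains a graph
$$t=\psi(s,u),\quad |s|,|u|\le\sigma,\qquad |D^i\psi|\le C_i\sigma^{1-i}.$$
Let $\Gamma_s$ be the part of this graph over a given $s$.

Let $n$ be the first integer with $\k^n\le\sigma/2$, and put $h=\k^{n/2}$. Then $n=O(m)$. Let $\mu_j$ be the product of the numbers $\|(Df|_{E^u})^{-1}\|^{-1}$ at the first $j$ points of the orbit of $x_m$, and put $\rho_j=h\mu_j/\mu_n$. Then $\rho_j\le\rho_n=h$ and $\rho_0/h\le\sigma/2$. For $|s|\le\sigma/2$, apply Lemma~\ref{branch} at the point of $W^s_r(x_m)$ over $s$, with $E''=E^u$, $\Gamma=\Gamma_s$ and $q=f^nx_m$. We obtain a map $\zeta$, independent of $s$, and right inverses $\Theta_s$ of $\zeta|_{\Gamma_s}$. By \eqref{tame},
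\begin{equation}\label{flat}
|D^{4k}(t\circ\Theta_s)|\le Ch^{2k}\le C\sigma^k .
\end{equation}

{\it Step 2. Interpolation.} For $\b$ in the closed unit ball of $E^u_q$, let $p_\b(s)$, $|s|\le r$, be the point over $s$ of the local stable leaf through $\Theta_0(\b)$. Put $t_\b=t\circ p_\b$ and $\zeta_\b=\zeta\circ p_\b$. By \eqref{leaf}, $\|\zeta_\b-\b\|_{C^j}\le C_jh$. For $|s|\le\sigma/2$, the point $p_\b(s)$ lies in $\Gamma_s$. The connectedness argument in the proof of Proposition~\ref{smoothing} then gives $p_\b(s)=\Theta_s(\zeta_\b(s))$.

Choose a finite subset $G$ of the unit ball on which interpolation by polynomials of degree less than $4k$ is uniquely solvable. Let $Q(s,\cdot)$ be the polynomial of degree less than $4k$ such that $Q(s,\zeta_\b(s))=t_\b(s)$ for $\b\in G$. Its coefficients have bounded derivatives of every order in $s$. For every $\b$ in the unit ball, the function
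$$e_\b(s):=t_\b(s)-Q(s,\zeta_\b(s))$$
is thus bounded in $C^k$. By \eqref{flat}, it is $O(\sigma^k)$ for $|s|\le\sigma/2$. Its Taylor polynomial of order $k-1$ at $0$ is then also $O(\sigma^k)$ on that ball. It follows that $|e_\b(s)|\le C(\sigma+|s|)^k$ for all $s$, and hence
\begin{equation}\label{resid}
|e_\b(s)|\le C\k^{mk}\quad\text{for }|s|\le\k^m .
\end{equation}

{\it Step 3. Approximation of $S$.} The point $f^my$ has $|s|\le\k^m/2$ and $\zeta=O(h)$. The planes on which $s$ and $t$ are constant lie in the unstable cone. Consequently $\chi:=(s,t,\zeta)\circ f^m$ is a coordinate system on a ball of radius $\L^{-O(m)}$ about $y$, and the derivatives of order $i$ of $\chi^{\pm1}$ are at most $C_i\L^{iO(m)}$. In this ball define
$$\Sigma:=\chi^{-1}\{t=Q(s,\zeta)\}.$$

Put $\delta=\L^{-C_1m}$, where $C_1$ is large and independent of $k$. By H\"older continuity of the holonomy, the local stable leaf of a point $y'\in B(y,2\delta)$ passes within $C\delta^c$ of $x$. Also, the image of the unit ball under $\Theta_0$ contains a neighborhood of $x_m$ in $\Gamma_0$ of radius $\L^{-O(m)}$. Hence, for large $C_1$, such a point $y'$ belongs to $S$ if and only if $f^my'$ is one of the points $p_\b(s)$. By \eqref{resid}, every point of $S\cap B(y,\delta)$ is within $C\L^{O(m)}\k^{mk}$ of $\Sigma$.

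Conversely, let $y'\in\Sigma\cap B(y,\delta)$ and $\chi(y')=(s,t,\xi)$, so that $|\xi|\le1/2$. The map $\b\mapsto\zeta_\b(s)$ is continuous and $O(h)$-close to the identity. By Brouwer's theorem, $\xi=\zeta_\b(s)$ for some $\b$. The points $f^my'$ and $p_\b(s)$ have the same $s$ and the same $\zeta$, and their $t$ coordinates differ by $O(\k^{mk})$. Their orbits stay close to that of $x_m$ up to time $n$. Their difference cannot be a nonzero vector of the unstable cone, since it would remain in that cone and the values of $\zeta$ would differ. Hence their $u$ coordinates also differ by $O(\k^{mk})$. Thus $y'$ is within $C\L^{O(m)}\k^{mk}$ of $S$.

Given $b\ge2$, we can choose $k$ so that these errors are at most $\delta^b$. If $C_1$ was taken large enough, then near $y$ the hypersurface $\Sigma$ is the graph, over a ball of radius $\delta^{1/4}$ in a hyperplane, of a function whose $i$th derivatives are $O(\delta^{(1-i)/4})$.

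{\it Step 4. Smoothness.} Take $b=2$. In $B(y,\delta)$, the set $S$ and a hyperplane $\Pi(y,\delta)$ through $y$ lie within $C\delta^{7/4}$ of each other. The radii $\delta$ form a geometric progression, and the estimate is uniform in $y$. Therefore the directions of $\Pi(y,\delta)$ converge at the rate $\delta^{3/4}$, and the limit depends continuously on $y$. It follows that, near any of its points, all secants of $S$ make a small angle with one fixed hyperplane. By invariance of domain, $S$ is locally the graph of a Lipschitz function over an open subset of this hyperplane.

Now let $b$ be any large integer. The hypersurfaces $\Sigma$ are graphs over the same hyperplane, with the same bounds. By Taylor's formula, on every ball of radius comparable to $\delta$, the function defining $S$ is within $C\delta^{b/2}$ of a polynomial of degree less than $b$. By Campanato's criterion, it is smooth.
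\end{proof}

The basic identity now allows us to cross the zeros of the amplitude.

\begin{Pro}\label{cross}
If $x\in Y$ and $y\in W^s_r(x)$, then $T_yS_y(\D_x)=E^s_y\oplus E^u_y$.
\end{Pro}

\begin{proof}
Let $W=W^s_r(x)$, let $A$ be given by Corollary~\ref{Y}, and put $U=\{A\ne0\}$. This is an open dense subset of $W$ containing $x$. By Propositions~\ref{disc} and~\ref{extend}, each $z\in U$ determines a continuous field of hyperplanes along $W$,
$$\Pi_z\colon y\mapsto T_yS_y(\D_z).$$
Since $\Pi_z(z)=E^s_z\oplus E^u_z$ and $U$ is dense, it suffices to show that $\Pi_z$ does not depend on $z$. By uniqueness of integral discs, the germs $S_y(\D_z)$ depend only on the connected component of $z$ in $U$.

Suppose that $y_0\in W$ lies in the closures of two components $U_1$ and $U_2$. Take $z_i\in U_i$, and let $S_i$ represent $S_{y_0}(\D_{z_i})$. For $z\in U_i$ near $y_0$, the germ of $S_i$ at $z$ is $\D_z$, and so contains the germ of $W^u(z)$. Local unstable leaves vary continuously in the $C^\infty$ topology. Hence $W^u(y_0)$ has contact of infinite order at $y_0$ with both $S_1$ and $S_2$.

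Let $\T$ be a smooth transversal to $W^s$ which contains the germ of $W^u(y_0)$. Then $S_1\cap\T$ and $S_2\cap\T$ are smooth and have the same dimension as $W^u(y_0)$. Thus, for every $k$,
$$\dist(p,S_2\cap\T)=O\big(\dist(p,y_0)^k\big),\qquad p\in S_1\cap\T .$$
Since the holonomy and its inverse are H\"older continuous, the same property holds on a transversal at every point of $W$. Therefore $\Pi_{z_1}=\Pi_{z_2}$.

Now let $y_0\in W$ be arbitrary. The $l$-jet of $A$ at $y_0$ is nonzero. So there is a coordinate box about $y_0$ in which, for some $j\le l$, a component of $\partial_1^jA$ has no zeros. By Rolle's theorem, each line of the box in the first direction contains at most $l$ points outside $U$. By the preceding paragraph, $\Pi_z$ is constant on the intersection of $U$ with such a line. After narrowing the box in the other directions, we may assume that all these lines meet one ball contained in $U$. Then $\Pi_z$ is constant on the intersection of $U$ with the box. Since $W$ is connected and $U$ is dense, it is constant on $U$.
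\end{proof}

\section{End of proof of Theorem~\ref{tech}}\label{final}

Let $Y'$ be the set of points which lie on an integral disc $\D$ such that $Y\cap\D$ is dense in $\D$. By Corollary~\ref{Y} and Proposition~\ref{disc}, $Y'$ is not empty.

Let $x\in Y'$ and $y\in W^s_r(x)$. By Proposition~\ref{extend}, the germ $S_y(\D_x)$ is represented by a smooth hypersurface $S$. The plaques of $S$ which come from points of $Y\cap\D_x$ have dense union in $S$. Along each of them, $S$ is tangent to $E^s\oplus E^u$ by Proposition~\ref{cross}, and $Y$ is dense by Corollary~\ref{Y}. By continuity, $S$ is an integral disc. Thus
\begin{equation}\label{sat}
y\in Y'\quad\text{and}\quad \D_y=S_y(\D_x).
\end{equation}
The same holds along unstable leaves. Hence $Y'$ is a union of accessibility classes.

Fix $x_0\in Y'$. Consider the chains $(x_0,\dots,x_m)$ with legs shorter than $r$ and with a prescribed sequence of stable and unstable legs. They form a separable metric space. By \eqref{sat} and induction on $m$, all chains sufficiently close to a given one end in a fixed representative of $\D_{x_m}$. By Lindel\"of's theorem, countably many integral discs cover the endpoints of all these chains. There are countably many choices of $m$ and of the sequence of legs. The accessibility class of $x_0$ is therefore covered by countably many integral discs. It has measure zero, so $f$ is not accessible. This proves Theorem~\ref{tech}, and with it Theorem~\ref{main}. \qed

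\section{Smooth conjugacies}\label{conj}

Theorem~\ref{tech} also applies to nonlinear equations. For conjugacies, it plays the part that Journ\'e's theorem plays in the Anosov case.

\begin{Cor}\label{conjcor}
Let $f$ be as in Theorem~{\rm\ref{main}}, and let $g$ be a smooth diffeomorphism of a closed manifold $M'$. Let $\Psi\colon M\to M'$ satisfy $\Psi\circ f=g\circ\Psi$. Then $\Psi$ is smooth in each of the following cases:
\begin{enumerate}
\item[(i)] $\Psi$ is H\"older continuous and uniformly smooth along $W^s$ and $W^u$;
\item[(ii)] $\dim M=3$ and $\Psi$ is a $C^1$ diffeomorphism.
\end{enumerate}
\end{Cor}

\begin{proof}
In case (i), embed $M'$ in a Euclidean space $V$ and extend $g^{\pm1}$ to smooth maps of $V$. Then $\Psi$ is admissible, and Theorem~\ref{tech} applies.

We reduce (ii) to (i) by a known one-dimensional argument (see \cite{dlL}, \cite{Go}). The map $g$ is partially hyperbolic for the splitting transported by $D\Psi$, and $\Psi$ sends stable leaves to stable leaves. Let a prime denote the absolute value of the derivative along these curves. For $y\in W^s_r(x)$, the conjugacy equation and the continuity of $\Psi'$ give
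$$\Psi'(y)=\Psi'(x)\prod_{n\ge0}\frac{f'(f^ny)}{f'(f^nx)}\ \prod_{n\ge0}\frac{g'(g^n\Psi(x))}{g'(g^n\Psi(y))}.$$
By \eqref{leaf}, the two products are uniformly smooth functions of $y$ and of $\Psi(y)$, respectively. Thus, along each leaf, $\Psi$ solves an ordinary differential equation with uniformly smooth right-hand side. The same holds along unstable leaves, so (i) applies.
\end{proof}

The passage from $C^1$ to $C^\infty$ in (ii) is not a matter of regularity along center leaves, since those leaves, when they exist, are in general only finitely differentiable. Gogolev \cite{Go} overcame this difficulty for conjugacies to a hyperbolic automorphism of the three-torus, by using the Diophantine properties of its linear foliations. In that setting $E^s\oplus E^u$ is integrable, so Corollary~\ref{conjcor} treats the opposite situation.

\begin{thebibliography}{BHHTU}

\bibitem[BRZ]{BRZ} M. S. Baouendi, L. P. Rothschild and D. Zaitsev, {\it Equivalences of real submanifolds in complex space}, J. Differential Geom. {\bf 59} (2001), 301--351.

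\bibitem[Br]{Br} M. Brin, {\it Topological transitivity of one class of dynamical systems and flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. {\bf 9} (1975), 8--16.

\bibitem[BHHTU]{BHHTU} K. Burns, F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Talitskaya and R. Ures, {\it Density of accessibility for partially hyperbolic diffeomorphisms with one-dimensional center}, Discrete Contin. Dyn. Syst. {\bf 22} (2008), 75--88.

\bibitem[BW]{BW} K. Burns and A. Wilkinson, {\it On the ergodicity of partially hyperbolic systems}, Ann. of Math. {\bf 171} (2010), 451--489.

\bibitem[Ca]{Ca} S. Campanato, {\it Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa {\bf 18} (1964), 137--160.

\bibitem[Di]{Di} Ph. Didier, {\it Stability of accessibility}, Ergodic Theory Dynam. Systems {\bf 23} (2003), 1717--1731.

\bibitem[Do]{Do} D. Dolgopyat, {\it Liv\v sic theory for compact group extensions of hyperbolic systems}, Mosc. Math. J. {\bf 5} (2005), 55--67.

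\bibitem[Go]{Go} A. Gogolev, {\it Bootstrap for local rigidity of Anosov automorphisms on the $3$-torus}, Comm. Math. Phys. {\bf 352} (2017), 439--455; arXiv:1407.7771.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, {\it Invariant manifolds}, Lecture Notes in Math. {\bf 583}, Springer, 1977.

\bibitem[Jo]{Jo} J.-L. Journ\'e, {\it A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana {\bf 4} (1988), 187--193.

\bibitem[KK]{KK} A. Katok and A. Kononenko, {\it Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. {\bf 3} (1996), 191--210.

\bibitem[Li]{Li} A. N. Liv\v sic, {\it Cohomology of dynamical systems}, Math. USSR Izv. {\bf 6} (1972), 1278--1301.

\bibitem[dlL]{dlL} R. de la Llave, {\it Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. {\bf 150} (1992), 289--320.

\bibitem[LMM]{LMM} R. de la Llave, J. M. Marco and R. Moriy\'on, {\it Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation}, Ann. of Math. {\bf 123} (1986), 537--611.

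\bibitem[PSW]{PSW} C. Pugh, M. Shub and A. Wilkinson, {\it H\"older foliations}, Duke Math. J. {\bf 86} (1997), 517--546.

\bibitem[TZ]{TZ} M. Tsujii and Z. Zhang, {\it Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. {\bf 197} (2023), 65--158.

\bibitem[Ve]{Ve} W. A. Veech, {\it Periodic points and invariant pseudomeasures for toral endomorphisms}, Ergodic Theory Dynam. Systems {\bf 6} (1986), 449--473.

\bibitem[Wi]{Wi} A. Wilkinson, {\it The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque {\bf 358} (2013), 75--165; arXiv:0809.4862.

\end{thebibliography}

\end{document}
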